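\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\st}{\mathrm{ST}}
\newcommand{\hO}{\widehat{O}}

\title{Approximating the lightest spanner of a minor-free graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an efficient bicriteria approximation scheme for minimum-weight spanners in minor-free graphs. Given an edge-weighted $K_h$-minor-free graph, any set of terminals and any $t\ge1$, a randomized algorithm finds a subgraph of stretch $(1+\eps)t$ on the terminals whose weight is at most $1+\eps$ times that of the lightest subgraph of stretch $t$. Its running time is $f(h,\eps)\,n^{O_h(1)}$, independent of $t$. Light-spanner theorems determine this optimum only up to a factor that depends on $h$ and $t$. For arbitrary weights, the best published approximation was a bicriteria constant factor, for planar graphs in which every vertex is a terminal. We also show that the loss in stretch is necessary: without it the problem is APX-hard for every rational $t>1$, even in planar graphs.
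\end{abstract}

\section{Introduction}

Let $G$ be a connected graph with positive edge weights and let $T$ be a set of at least two \emph{terminals}. A \emph{$t$-spanner for $T$} is a subgraph $H$ with $d_H(u,v)\le t\cdot d_G(u,v)$ for all $u,v\in T$.\footnote{Notation and the known results that we use are collected in Appendix~\ref{app:tools}.} Write $\opt_t$ for the least weight of such a subgraph and $\st$ for the weight of a minimum Steiner tree of $T$.

Alth\"ofer et al.~\cite{ADDJS93} proved that $\opt_{1+\delta}=O(\st/\delta)$ when $G$ is planar and $T=V(G)$. Borradaile, Le and Wulff-Nilsen~\cite{BLW17} obtained a bound $O_{h,\delta}(\st)$ for $K_h$-minor-free graphs, and Cohen-Addad, Filtser, Klein and Le~\cite{CFKL20} extended it to all terminal sets. These theorems describe the worst graph in the class. They do not find a spanner that is nearly the lightest for the graph at hand. Even in planar graphs, the greedy $(1+\delta)$-spanner can weigh $\Omega(1/\delta)$ times the optimum, and computing the optimum is NP-hard~\cite{LSTTZ25}.

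Two earlier results address the optimum itself, both for $T=V(G)$. Dragan, Fomin and Golovach~\cite{DFG11} gave an efficient approximation scheme for apex-minor-free graphs when $t$ is fixed and the weights are bounded integers. For planar graphs with unrestricted integer weights, Le, Solomon, Than, T\'oth and Zhang~\cite{LSTTZ25} find a spanner of stretch $1+\delta\cdot2^{O(\log^*(1/\delta))}$ and weight $O(\opt_{1+\delta})$. They also explain why layering, contraction decomposition and additive low-treewidth embeddings do not seem to apply to the weighted problem. We bring both losses down to $1+\eps$, for every excluded minor and every terminal set.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an edge-weighted $K_h$-minor-free graph on $n$ vertices, terminals $T$, $t\ge1$ and $\eps>0$, returns a $(1+\eps)t$-spanner for $T$ in time $f(h,\eps)\,n^{O_h(1)}$. With probability at least $2/3$, its weight is at most $(1+\eps)\opt_t$.
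\end{theorem}

The loss in weight is unavoidable because large $t$ gives the Steiner tree problem. The loss in stretch is unavoidable too (Appendix~\ref{app:hard}).

\begin{theorem}\label{thm:hard}
For every fixed rational $t>1$, finding a minimum-weight $t$-spanner for a given terminal set is APX-hard in planar graphs.
\end{theorem}

\subsection{Implications: Steiner trees and sparsest spanners}

For large $t$, Theorem~\ref{thm:main} specializes to an efficient scheme for Steiner tree in minor-free graphs. A scheme for this problem was asked for in~\cite{BLW17}, and Le~\cite{Le26} recently gave one with running time $n^{O_h(1/\eps)}$.

In unweighted graphs with $T=V(G)$ the loss in stretch disappears. This extends the unweighted case of~\cite{DFG11} to all excluded minors.

\begin{corollary}\label{cor:unw}
In unweighted $K_h$-minor-free graphs, a $t$-spanner with at most $1+\eps$ times the minimum number of edges can be found in randomized time $f(h,\eps)\,n^{O_h(1)}$, for every $t$.
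\end{corollary}

\subsection{Techniques}

We first replace the stretch constraints by a family of constraints that a near-optimal solution satisfies using paths of total length $O_{h,\eps}(\st)$. We can then afford to give up on a small fraction of these constraints and pay for them separately. If all paths had comparable lengths, shifting in the style of Baker~\cite{Baker94} would now finish the proof.

The difficulty is that a long path shares edges with paths of every smaller scale. It must be followed through $\Theta(\log n)$ levels of a decomposition, and it cannot take a detour at each of them. We show that only a constant number of long paths need to be followed in any region. When many run side by side, we merge them onto one new \emph{highway} and stop following that portion of them. Each portion of a path is merged at most once, so the errors do not accumulate.

The charging for highways is in the spirit of Arora's patching~\cite{Arora98}, and highways resemble the helper edges of~\cite{LSTTZ24}. Our dynamic program chooses among several partitions of each region, an idea used by Bartal, Gottlieb and Krauthgamer~\cite{BGK16} and by Cohen-Addad~\cite{CA22}. The excluded minor enters only through the known results in Appendix~\ref{app:tools}.

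\subsection{Future directions}

Our function $f$ grows very quickly. For $t=1+\delta$, Theorem~\ref{thm:main} improves both guarantees of~\cite{LSTTZ25} for every fixed $\delta$, but their running time is polynomial in $1/\delta$ and ours is not. Theorem~\ref{thm:hard} uses non-terminal vertices, so it leaves open whether the weighted case $T=V(G)$ has a scheme with no loss in stretch.

\section{Reducing to a light family of constraints}\label{sec:reduce}

It suffices to prove Theorem~\ref{thm:main} with $O(\eps)$ in place of $\eps$, for $h\ge5$ and $1/\eps$ a large integer. We write $d=d_G$ and $\opt=\opt_t$; note that $\st\le\opt$. The letter $f$ denotes functions of $h$ and $\eps$ that may change between occurrences.

We use a second parameter $\eta$, where $\kappa=1/\eta$ is a power of two that is sufficiently large in terms of $h$ and $\eps$. The notation $\hO(\cdot)$ hides factors that depend on $h$ and $\eps$ but \emph{not on $\eta$}. Thus a cost of $\hO(\eta)\st$ is an arbitrarily small fraction of $\eps\opt$.

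A \emph{link} $xy$ is an abstract edge whose length and cost are $d(x,y)$, and a \emph{network} is a collection of links. Replacing links by shortest paths turns a network into a subgraph without increasing its cost or its distances.

By Appendix~\ref{app:unit} we may assume that $G=(V,E)$ is unweighted and that terminals are at least $3/\eps$ apart. By Appendix~\ref{app:light}, at the price of failure probability $1/10$, we may also assume that $|E|\le f\log n\cdot\st$, where $n\ge|V|$. Theorem~\ref{thm:main} therefore follows from the next lemma.

\begin{lemma}\label{lem:main}
Under these assumptions, one can compute in time $f\cdot n^{O_h(1)}$ a network of stretch $(1+O(\eps))t$ on $T$ that costs $(1+O(\eps))\opt$ with probability at least $4/5$.
\end{lemma}

The results of this section do not use the bound on $|E|$, so Appendix~\ref{app:light} may rely on them. We first bound $t$, using a reweighting trick of Bartal, Filtser and Neiman~\cite{BFN19}.

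\begin{lemma}\label{lem:K}
There is $K=K(h,\eps)\ge2$ such that every connected subgraph $H$ can be extended, in polynomial time, to a $K$-spanner for $V(H)$ of weight at most $(1+\eps)w(H)$.
\end{lemma}
\begin{proof}
Let $c\ge1$ be the lightness in Theorem~\ref{thm:subset} for stretch $2$. Multiply the weights of the edges of $H$ by $\eps/c$, and add the resulting subset spanner for $V(H)$. The added edges weigh at most $\eps w(H)$. In the original weights the stretch is at most $K=2c/\eps$.
\end{proof}

Applied to a Steiner tree, this gives $\opt_K\le(1+\eps)\st$. We may therefore assume $t\le K$.

\begin{proof}[Proof of Corollary~\ref{cor:unw}]
We may take $t$ to be an integer. If $t\ge K$, apply Lemma~\ref{lem:K} to a spanning tree. Otherwise apply Theorem~\ref{thm:main} with accuracy below $\min\{\eps,1/K\}$. The ends of each edge are then at distance less than $t+1$, hence at most $t$.
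\end{proof}

\subsection{Items}

\begin{lemma}\label{lem:items}
One can compute sets $T_s\subseteq T$, for powers of two $s\le|V|$, such that the points of $T_s$ are at least $s$ apart, $\sum_s s|T_s|=\hO(\st)$, and every network $N$ satisfying
\begin{equation}\label{eq:req}
d_N(u,v)\le t\,(d(u,v)+18s)\qquad\text{for all $s$ and all $u,v\in T_s$ with $d(u,v)\le4s/\eps$}
\end{equation}
has stretch $(1+O(\eps))t$ on $T$.
\end{lemma}
\begin{proof}
Let $S$ be a connected $(1+\eps)$-spanner for $T$ of weight $\hO(\st)$ (Theorem~\ref{thm:subset}). The \emph{height} of a vertex is its distance to $T$. Take an $s$-net of the vertices of $S$ with height in $[s,2s]$, move each net point to a nearest terminal, and let $T_s$ be an $s$-net of the result. Every vertex of $S$ with height in $[s,2s]$ is then within $4s$ of $T_s$.

The open balls of radius $s/2$ around the points of the first net are disjoint. Each contains at least $s/2$ vertices of $S$, all with height in $(s/2,5s/2)$. Hence $\sum_s s|T_s|\le6|V(S)|$.

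Let $u,v\in T$ and let $Q$ be a shortest $u$-to-$v$ path in $S$. An \emph{$s$-hill} is a maximal subpath of $Q$ with all heights at least $s$, provided its length is at least $s/\eps$. Its ends have height exactly $s$, and each $2s$-hill lies in an $s$-hill. The hills that contain no hill of larger scale are disjoint, so the scales of all hills sum to at most $2\eps|Q|$. Since terminals are $3/\eps$ apart, at most $\eps|Q|$ edges lie outside the $1$-hills.

Deleting the edges of the $2s$-hills from the $s$-hills leaves subpaths that we call \emph{$s$-shelves}. Their number is at most the number of $s$-hills plus the number of $2s$-hills, so the scales of all shelves sum to at most $3\eps|Q|$. The ends of an $s$-shelf have height $s$ or $2s$, and each of its subpaths of length $2s/\eps$ has a vertex of height below $2s$. We can thus cut it, at vertices with height in $[s,2s]$, into \emph{segments} of length at most $3s/\eps$, all but the last of length at least $s/\eps$. The scales of all segments sum to at most $4\eps|Q|$.

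Move the ends of each segment of scale $s$ to points of $T_s$ within distance $4s$. By~\eqref{eq:req}, $N$ joins these two points by a path of length at most $t(\lambda+26s)$, where $\lambda$ is the length of the segment. To complete a walk from $u$ to $v$ we must bridge gaps between terminals, whose distances sum to at most $33\eps|Q|<d(u,v)$. By induction on the distance, each gap has stretch at most $2t$. Therefore
\[d_N(u,v)\le t(1+104\eps+66\eps)|Q|\le(1+170\eps)(1+\eps)\,t\,d(u,v)\le2t\,d(u,v).\qedhere\]
\end{proof}

A pair $(u,s)$ with $u\in T_s$ is an \emph{item} of \emph{scale} $s$; we usually write just $u$. Two distinct items of scale $s$ are a \emph{required pair} if their distance is at most $4s/\eps$, and are \emph{close} if it is at most $5s/\eps$.

Subdividing every edge into $2^a$ edges multiplies all distances, costs and scales by $2^a$ and preserves Lemma~\ref{lem:items}. We do this now, for a bounded $a$ that is specified later. No constant below depends on $a$.

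\subsection{Hubs and strands}

Let $r_s=10Ks/\eps$. Theorem~\ref{thm:hubs} gives each vertex $v$ a set $W_s(v)$ of at most $\sigma=\hO(1)$ \emph{hubs} within distance $2r_s$ of $v$, such that
\begin{equation}\label{eq:hub}
\text{every $u$-to-$v$ path of length at most $r_s$ passes within $s/K$ of $W_s(u)\cap W_s(v)$.}
\end{equation}
To \emph{open a station} of scale $s$ at $y$ is to link $y$ to all of $W_s(y)$, at cost $\hO(s)$. By~\eqref{eq:hub}, two stations $y,y'$ of scale $s$ with $d(y,y')\le r_s$ are then joined by a path of length at most $d(y,y')+2s$. We record this as a \emph{station edge} of length $d(y,y')+2s$.

A hub is \emph{popular} at scale $s$ if it lies in $W_s(u)$ for at least $m$ items $u\in T_s$. There are at most $\sigma|T_s|/m$ such hubs. Fix $m=\hO(1)$ so large that spending $2\sigma r_s$ on each popular hub costs at most $\eps\st$ over all scales. Open a station at every popular hub.

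Two items of equal scale are \emph{partners} if they share an unpopular hub. The \emph{targets} of an item are its popular hubs and its partners. To \emph{buy} an item is to link it to all its targets, at cost $\hO(s)$. By~\eqref{eq:hub}, a required pair satisfies~\eqref{eq:req} if both its items are bought. We also fix a shortest path from each item to each of its hubs, and call these its \emph{canonical paths}.

The next lemma is used only in the analysis.

\begin{lemma}\label{lem:strands}
There are paths, called \emph{strands}, one from each item to each of its targets, such that:
\begin{enumerate}
\item[(i)] their union $H$ weighs at most $(1+4\eps)\opt$, and a strand of scale $s$ has length $\hO(s)$;
\item[(ii)] a subpath of a strand with ends $x,y$ has length at most $\kappa\,d(x,y)$;
\item[(iii)] close items $u,v$ are joined by a walk $Q_{uv}$ of length at most $t\,d(u,v)+2s$. If they are partners, $Q_{uv}$ is a strand of $u$ and its reverse is a strand of $v$. Otherwise it consists of their strands to a common popular hub.
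\end{enumerate}
\end{lemma}
\begin{proof}
Join every popular hub to an optimal spanner $H^*$ by a shortest path, at total cost at most $\eps\st$. Apply Lemma~\ref{lem:K}, and let the strands be shortest paths in the resulting graph, chosen symmetrically for partners.

If close items are not partners, then by~\eqref{eq:hub} their shortest path in $H^*$ passes within $s/K$ of a common popular hub. The new graph reaches that hub from the path within distance $s$. This gives (iii).

While a subwalk of a strand violates (ii), replace it by a shortest path of $G$, again symmetrically for partners. Each replacement reduces the total length of the strands by at least $\kappa-1$ times the weight that it adds. The total length is initially $\hO(\st)$, so the added weight is $\hO(\eta)\st$.
\end{proof}

Fix $C=\hO(1)$ such that an item of scale $s$ has at most $C$ strands and at most $C$ canonical paths, each of length at most $Cs$.

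\subsection{Proof overview}

Let $\Lambda=\kappa^{5\kappa}$ and $\delta_i=\Lambda^i/2$. An item of scale $s$, and each of its strands, has \emph{level} $i\ge1$ if
\begin{equation}\label{eq:window}
\eta^{-3}\delta_{i-1}\le s\le\eta^2\delta_i .
\end{equation}
If the subdivision exponent $a$ is uniform in $\{0,\dots,\log\Lambda-1\}$, then an item has no level with probability at most $\eta$. We take the best $a$ and buy the items with no level, at cost $\hO(\eta)\st$. Let $L=O(\log n)$ be least with $\eta^2\delta_L\ge|V|$.

We recursively partition $V$ into \emph{regions}. A region of level $i$ has diameter at most $\delta_i$ and is responsible for the level-$i$ items in it. It must also carry some parts of strands of higher levels. A \emph{run} of a strand in a set $X$ is a maximal subpath contained in $X$. In the analysis, a region $X$ of level $i\ge1$ receives some of the runs in $X$ of higher-level strands. We call these its \emph{pieces}, and maintain the following \emph{load invariants} for constants $D$ and $A$.
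\begin{description}
\item[L1] The pieces belong to at most $D$ strands.
\item[L2] Counting two ends per piece, there are at most $4A$ ends. At most $3A$ of them lie in any set of diameter at most $\delta_{i-1}$.
\end{description}
Thus a region interacts with the higher levels through a constant number of paths. Section~\ref{sec:dp} gives a dynamic program over solutions of this form. Section~\ref{sec:inv} shows that the invariants can be maintained at expected extra cost $\hO(\eta)\st$.

With $\beta$ and $\tau=\tau(h,\gamma)$ as in Lemma~\ref{lem:decomp} below, the remaining parameters are, in order,
\[\gamma=\frac\eta\Lambda,\quad b=\kappa\tau\Lambda\log\Lambda,\quad D=\max\{2Cb,\,16\kappa(\kappa\Lambda+1)^2\},\quad A=4\beta D\kappa\Lambda+Cb\Lambda,\quad k=10A.\]
All are functions of $h$ and $\eps$. Finally, choose $\Gamma=f\log^2n$ with $\Gamma\ge\kappa(k+b)\Lambda L|E|/\st$.

\section{The dynamic program}\label{sec:dp}

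We use the following combination of known results, proved in Appendix~\ref{app:tools}. A node of a forest counts as its own ancestor.

\begin{lemma}\label{lem:decomp}
For all $\gamma,R>0$ one can sample, in time $f(h,\gamma)n^{O_h(1)}$, a \emph{decomposition at scale $R$}. It consists of a partition of $V$ into \emph{parts} of diameter at most $R$, a set $Z$ of parts, and a rooted forest of depth at most $\tau(h,\gamma)$ on the other parts, such that, for some $\beta=\beta(h)\ge1$:
\begin{enumerate}
\item[(i)] a ball of radius $r$ is cut by the partition with probability at most $\beta r/R$;
\item[(ii)] a walk of length $\lambda$ meets $Z$ with probability at most $\gamma(1+\beta\lambda/R)$;
\item[(iii)] of two adjacent parts outside $Z$, one is an ancestor of the other.
\end{enumerate}
\end{lemma}

Fix a \emph{center} vertex in each part. By (iii), a walk that avoids $Z$ visits a part that is an ancestor of all the parts it visits. We call this its \emph{top} part.

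\subsection{Regions and splits}

A \emph{split} of a region $X$ of level $i\ge1$ is a fresh decomposition of $G$ at scale $R=\delta_{i-1}$. The nonempty intersections of $X$ with the parts are the \emph{children} of $X$; they are regions of level $i-1$. An edge joining two children is a \emph{cut edge}, and its ends are \emph{ports}.

A level-$i$ item $(u,s)$ is \emph{internal} if $B(u,6\kappa Cs)\subseteq X$. A part is \emph{heavy} if its subtree contains more than $b$ internal items. A \emph{block} is the union of the children in a maximal subtree with no heavy part. Hence a block has at most $b$ internal items, and all common ancestors of two different blocks are heavy. A block, or $X$ itself, is \emph{fat} if it contains more than $\Gamma$ ports. An internal item is \emph{eligible} if it lies in a block that is not fat and its canonical paths avoid $Z$.

The root region is $V$, with level $L$ and \emph{budget} $c\lceil\log n\rceil$ for a large absolute constant $c$. A region of positive level with budget $q$ gets $q$ independent splits, and the children of the $j$th split have budget $q-j$. There are $2^q$ sequences of positive integers with sum at most $q$, so the total number of regions is $n^{O(1)}$.

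The \emph{portals} of a region are the ports of the non-fat regions and non-fat blocks passed on the way to it from the root. There are at most $2L\Gamma$ of them.

\subsection{Subproblems and configurations}

A \emph{request} $(p,q,\lambda)$ asks for a $p$-to-$q$ path of length at most $\lambda$, where $\lambda\in[d(p,q),4|V|]$ is a nonnegative integer power of $1+\eta/L$. A \emph{subproblem} is a region $X$ with at most $k$ requests between portals that lie in $X$. If $X$ has level $i$, a \emph{configuration} for the subproblem consists of the following.
\begin{itemize}
\item One of the splits of $X$.
\item A \emph{trunk}: at most $k$ links and requests. Their ends are portals of $X$ or, if $X$ is not fat, ports of $X$.
\item For each non-fat block, a \emph{plan}: a set of its eligible items, which are \emph{kept}, and at most $k$ links and requests. Their ends are ports of the block, its eligible items, their targets, or centers of its heavy ancestors.
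\end{itemize}
Each request has both ends in one child; for a plan, this child lies in the block. The requests in each child must form a subproblem.

The configuration pays for its links and for the subproblems of all children. It also buys every level-$i$ item of $X$ that is not kept, and it opens a station at the center of each heavy part for each scale of level $i$.

Regard a request $(p,q,\lambda)$ as an edge of length $\lambda$. For a kept item $(u,s)$, let $\lambda_u(\cdot)$ denote distance from $u$ in the graph formed by the trunk, the plan of its block, and the scale-$s$ station edges among the popular hubs and the heavy centers of this split. Let $[x]_s$ be $x$ rounded up to a multiple of $s$, or $\infty$ if $x>r_s$. For kept items $u,v$ of scale $s$ in different blocks, put
\[\tilde d(u,v)=\min_y\big([d(u,y)]_s+[d(v,y)]_s\big),\qquad\tilde\lambda(u,v)=\min_y\big([\lambda_u(y)]_s+[\lambda_v(y)]_s\big),\]
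where $y$ ranges over the centers of their common ancestors.

The configuration is \emph{valid} if the trunk satisfies the requests of $X$ and the following hold for every kept item $(u,s)$.
\begin{description}
\item[V1] If $u,v$ is a required pair, then $\lambda_u(x)+d(x,v)\le t\,d(u,v)+12s$ for some target $x$ of $v$.
\item[V2] If moreover $v$ is kept in the same block, then $\lambda_u(v)\le t\,d(u,v)+12s$.
\item[V3] If $(v,s)$ is kept in another block and $\tilde d(u,v)\le5s/\eps$, then $\tilde\lambda(u,v)\le t\,\tilde d(u,v)+12s$.
\end{description}

The value of a subproblem is the least cost of a valid configuration. One always exists if there is a split: link the ends of each request and keep no item. A region with no split links the ends of each request and buys all its items of level at most $i$. The output is the solution for the root with no requests, together with the stations at popular hubs and the bought items that have no level.

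\begin{claim}\label{clm:sound}
The output always satisfies~\eqref{eq:req}.
\end{claim}
\begin{proof}
By induction on the level, all requests are satisfied. So $\lambda_u$ bounds distances in the output from above.

Consider a required pair $u,v$ that is not bought at both ends, say with $u$ kept in $X$. Then $v\in X$ because $u$ is internal. If $v$ is bought we use V1, and if it is kept in the same block we use V2.

Otherwise $v$ is kept in another block. By~\eqref{eq:hub}, two canonical paths form a $u$-to-$v$ walk of length at most $d(u,v)+2s$, and this walk avoids $Z$. The center of its top part shows that $\tilde d(u,v)\le d(u,v)+4s+2R\le d(u,v)+6s\le5s/\eps$. Now V3 gives~\eqref{eq:req}.
\end{proof}

\begin{claim}\label{clm:time}
The output can be computed in time $f\cdot n^{O_h(1)}$.
\end{claim}
\begin{proof}
The numbers of subproblems per region, trunks per split and plans per block are each at most $(f\log n)^{f}$, which is at most $f\cdot n$ for a larger $f$. Fix a subproblem, a split and a trunk. This determines the subproblems of the children outside the non-fat blocks. The cost of a plan, including its children, and conditions V1 and V2 then depend on that plan alone.

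It remains to enforce V3. Let $z$ be a heavy part or the root of a block. The \emph{type at $z$} of a kept item $(u,s)$ in the subtree of $z$ consists of $s$ and the values $[d(u,y)]_s$ and $[\lambda_u(y)]_s$ for the centers $y$ of the proper ancestors of $z$. There are at most $f$ types. For each set of types we compute the cheapest choice of plans in this subtree that satisfies V3 there and yields exactly that set.

At a heavy part we merge the subtrees below it one at a time. For items in two different subtrees, the common ancestors are exactly the ancestors of this part, so their types determine whether V3 holds. Items in different trees impose no condition on each other.
\end{proof}

\section{Achieving the load invariants}\label{sec:inv}

We now turn the strands into cheap valid configurations, from the root down. Until the end of the section, suppose that every region of positive level has an infinite sequence of independent splits.

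The root has no pieces. Let $X$ be a region of level $i\ge1$ whose pieces satisfy L1 and L2, and let $R=\delta_{i-1}$. The strands to which these pieces belong are \emph{old}. By Lemma~\ref{lem:strands}(ii), all pieces of one strand lie on a subpath of length at most $\kappa\delta_i=\kappa\Lambda R$.

\subsection{Phase 1: Choosing a split}

If $i\ge2$, call a set \emph{dense} if it has diameter at most $\delta_{i-2}$ and contains more than $2A$ ends of pieces. By L2, any two dense sets intersect. If there is one, fix a vertex $z$ in it. Then all dense sets lie in $B(z,2\delta_{i-2})$.

A split is \emph{acceptable} if the pieces traverse cut edges at most $4\beta D\kappa\Lambda$ times and, when $z$ is defined, $B(z,4\delta_{i-2})$ is not cut. By Lemma~\ref{lem:decomp}(i) and Markov's inequality, this has probability at least $1-\frac14-\frac{4\beta}\Lambda\ge\frac12$.

We choose the first acceptable split. Conditioned on the choices at higher levels, any event is at most twice as likely for the chosen split as for a fresh one.

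\subsection{Phase 2: Merging old strands}

If $X$ is fat, replace each piece by a link between its ends, and let these links form the trunk. No run of an old strand survives.

Suppose that $X$ is not fat. A child is \emph{crowded} if it meets pieces of more than $D/2$ strands. Let $J$ be a $3R$-net of the vertices in crowded children. The children that contain points of $J$ are distinct and at least $R$ apart, so the pieces of one strand meet at most $\kappa\Lambda+1$ of them. Double counting and L1 give
\[|J|\le2(\kappa\Lambda+1).\]
This bound does not depend on $D$, which is what makes merging possible.

The \emph{core} of a piece is its subpath between its first and last vertices in crowded children, if it has any. A core is \emph{long} if its length is at least $\kappa R$, and \emph{short} otherwise. Label each long core by an ordered pair of points of $J$ within $3R$ of its two ends.

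For each label carried by at least $\kappa$ long cores, create a \emph{highway}: a link between the ends of the shortest of these cores. Replace each of the cores by the highway and two links of length at most $6R$. This costs at most $13\eta$ times the total length of the replaced cores, and lengthens each by a factor of at most $1+12\eta$. At most $\kappa|J|^2\le D/4$ long cores are not replaced.

Each piece consists of runs in children joined by cut edges, and a core consists of whole runs. The runs outside replaced cores \emph{survive} and become pieces of the children. The trunk consists of the new links, the cut edges traversed outside replaced cores, and a request for each surviving run that has an edge. We set the lengths of requests in Section~\ref{sec:valid}.

A child is \emph{full} if it contains surviving runs of more than $D/2$ old strands.

\begin{claim}\label{clm:full}
Let $P$ be a strand of an internal item $(u,s)$. The runs of $P$ in full children have total length at most $12\eta s$.
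\end{claim}
\begin{proof}
The children met by $P$ lie in $B(u,2Cs)$. If an old strand has two vertices in this ball, then the subpath between them has length at most $4\kappa Cs$, so it lies in $B(u,6\kappa Cs)\subseteq X$. Pieces are runs in $X$, so each old strand has at most one piece that meets the ball. Hence at most $D$ cores meet it.

A full child is crowded, so its surviving runs lie in cores that were not replaced. It therefore meets more than $D/4$ short cores. Take a $2\kappa R$-net of the vertices of $P$ in full children. The children of different net points are at least $\kappa R$ apart, so they meet disjoint sets of short cores. Thus the net has at most three points.

The vertices of $P$ within $2\kappa R$ of one net point lie on a subpath of length at most $4\kappa^2R$. The total is at most $12\kappa^2R\le12\eta s$, by~\eqref{eq:window}.
\end{proof}

\subsection{Phase 3: Admitting new strands}

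Keep an eligible item if each of its strands avoids $Z$ and has at most $\Lambda$ cut edges. Let $P$ be a strand of a kept item $(u,s)$.

If $P$ meets a heavy part, its \emph{exit} is its first vertex in such a part. We then stop $P$ just before the exit, and link the last remaining vertex to the center of that part. This link has length at most $R+1\le3R$. Otherwise the exit of $P$ is its target, and we retain all of $P$. By Lemma~\ref{lem:decomp}(iii), the retained path lies in the block of $u$, and a heavy part at which it stops is an ancestor of that block.

On the retained path, consider the first run, the last run and every run in a full child. Replace each of these by a link between its ends. The other runs become pieces of the children.

The plan of the block consists of all these links, a request for each new piece that has an edge, and the cut edges of retained paths that are not already in the trunk. By Claim~\ref{clm:full}, the links other than cut edges cost $O(\eta s)$ per strand.

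\begin{claim}\label{clm:inv}
If $i\ge2$, every child satisfies L1 and L2.
\end{claim}
\begin{proof}
A full child receives no new strand. Any other child receives at most $D/2$ old strands and at most $Cb\le D/2$ new ones. This gives L1.

A child has diameter at most $\delta_{i-1}$, so it inherits at most $3A$ ends from the pieces of $X$. Each of its other ends comes from a traversal of a cut edge by an old piece or by a new strand of its block. There are at most $4\beta D\kappa\Lambda+Cb\Lambda=A$ of these.

Now consider a subset of the child with diameter at most $\delta_{i-2}$. If it is not dense, it has at most $2A+A$ ends. If it is dense, then it and its neighbors lie in $B(z,4\delta_{i-2})$, which is not cut. It then contains no port, so it has only inherited ends, and there are at most $3A$ of those.
\end{proof}

The same counts show that the trunk and each plan have at most $k=10A$ elements. All ends of pieces are portals, since new ends are ports of a non-fat region or block. Regions of level $0$ are single vertices and need no requests.

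\subsection{Validity and cost}\label{sec:valid}

We assign lengths to requests from the bottom up. A piece of $X$ corresponds to a walk in the trunk of $X$. Its request gets the length of that walk, rounded up to a power of $1+\eta/L$. A replaced core is not modified at lower levels. By induction, a piece $P$ of a level-$i$ region therefore gets length at most
\[(1+\eta/L)^i(1+12\eta)|P|=(1+O(\eta))|P|.\]
So for a strand of a kept item $(u,s)$, the corresponding walk in the trunk and plan is at most $O(\eta)Cs+3R\le s$ longer than the strand up to its exit.

\begin{claim}\label{clm:valid}
The configurations are valid.
\end{claim}
\begin{proof}
The trunk satisfies the requests of $X$ by construction. Let $u$ be kept, let $v$ be close to $u$, and let $Q=Q_{uv}$.

Unless $u,v$ are partners and $Q$ meets no heavy part, the walk that represents the strand of $u$ ends at a station within $R$ of its exit. Let $p$ be a vertex of $Q$ at or after that exit, and let $y$ be a popular hub or heavy center within $R$ of $p$. Since $|Q|+2R\le r_s$, one station edge leads to $y$. Hence
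\begin{equation}\label{eq:reach}
\lambda_u(y)\le|Q[u,p]|+s+2R+2s\le|Q[u,p]|+4s.
\end{equation}

For V1, take $x=u$ if $u,v$ are partners. Otherwise let $x$ be the popular hub at which their strands meet, and apply~\eqref{eq:reach} with $p=y=x$.

For V2, the exceptional case gives $\lambda_u(v)\le|Q|+s$ directly. Otherwise apply~\eqref{eq:reach} with $p$ the exit of the strand of $v$, and then follow the walk of that strand backwards. This gives $\lambda_u(v)\le|Q|+5s\le t\,d(u,v)+7s$.

For V3, the items are close because $d\le\tilde d$. The walk $Q$ avoids $Z$. Its top part is a common ancestor of two blocks, so it is heavy. Apply~\eqref{eq:reach} from both ends of $Q$, with $y$ the center of that part. After rounding, $\tilde\lambda(u,v)\le|Q|+10s\le t\,\tilde d(u,v)+12s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The stretch follows from Claim~\ref{clm:sound} and Lemma~\ref{lem:items}, and the running time from Claim~\ref{clm:time}. We bound the cost of the configurations just built.

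An edge of $H$ is a cut edge in only one chosen region, and is paid for at most once there. So cut edges cost at most $w(H)\le(1+4\eps)\opt$. Each of the other costs has expectation $\hO(\eta)\st$, as follows.
\begin{itemize}
\item \emph{Highways and Phase 3 links.} Each edge of a strand lies in at most one replaced core of that strand, over all levels. So these links cost $\hO(\eta s)$ per item of scale $s$.

\item \emph{Heavy parts.} A region with $q$ internal items has at most $\tau q/b$ heavy parts. A level has at most $\log\Lambda$ scales, and a part contains at most one item of each. Opening the stations and buying these items costs $\hO(\tau q\delta_i\log\Lambda/b)=\hO(\eta qR)$. Each of the $q$ items has scale at least $R$.

\item \emph{Fat regions and blocks.} The chosen splits of level $i$ have $\hO(|E|/R)$ ports in expectation. They therefore have $\hO(|E|/(R\Gamma))$ fat regions and fat blocks in expectation. Each costs $\hO((k+b)\delta_i)$ in links or bought internal items. The sum over all levels is $\hO((k+b)\Lambda L|E|/\Gamma)=\hO(\eta)\st$.

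\item \emph{Other bought items.} An item $(u,s)$ of level $i$ fails to be internal only if a split at a higher level cuts $B(u,6\kappa Cs)$. This has probability $\sum_{j\ge i}\hO(\kappa s/\delta_j)=\hO(\eta)$. A strand or canonical path of the item is cut $\hO(s/R)=\hO(\eta^2\Lambda)$ times in expectation. It thus has more than $\Lambda$ cut edges, or meets $Z$, with probability $\hO(\eta)$. Buying the item costs $\hO(s)$.
\end{itemize}
By Markov's inequality these costs total at most $\eps\st$ with probability at least $9/10$.

Finally we restore the budgets. For a fixed vertex, we try splits along its chain of regions until $L$ have been accepted, and each trial succeeds with conditional probability at least $1/2$. By a Chernoff bound and a union bound, with probability at least $9/10$ no vertex needs more than $c\lceil\log n\rceil$ trials. All our configurations are then available to the dynamic program. The stations at popular hubs and the items with no level add $O(\eps)\st$.
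\end{proof}

\appendix

\section{Notation and known results}\label{app:tools}

We write $w(H)$ for the weight of a subgraph, $|Q|$ for the length of a walk, and $B(v,r)$ for the closed ball of radius $r$ around $v$. Diameters are measured in $G$. An \emph{$r$-net} of a set is a maximal subset with pairwise distances at least $r$. A partition \emph{cuts} a set that meets more than one part. The depth of a forest counts nodes, and logarithms are binary. For $h\ge4$, subdividing edges preserves $K_h$-minor-freeness.

In the following results $G$ is $K_h$-minor-free, and running times are polynomial for fixed $h$.

\begin{theorem}[\cite{CFKL20}]\label{thm:subset}
For every $T$ and $\alpha\in(0,1]$, one can compute a $(1+\alpha)$-spanner for $T$ of weight $O_h(\mathrm{poly}(1/\alpha))\,\st$.
\end{theorem}

\begin{theorem}[\cite{BP24}]\label{thm:hubs}
For $r>\rho>0$, one can compute sets $W(v)\subseteq B(v,r+2\rho)$, of size bounded in terms of $h$ and $r/\rho$, such that every $u$-to-$v$ path of length at most $r$ passes within $\rho$ of $W(u)\cap W(v)$.
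\end{theorem}

This restates the bound of Bourneuf and Pilipczuk on metric weak coloring numbers. They compute an ordered partition into parts of diameter at most $\rho$ in which each part $X$ weakly reaches a bounded number of parts. Here $X$ weakly reaches $Y$ if some path of length at most $r$ from $X$ to $Y$ meets no part earlier than $Y$. Fix a representative of each part, and let $W(v)$ contain the representatives of the parts weakly reached from the part of $v$. The earliest part on a path is weakly reached from both ends.

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Partitions of diameter at most $R$ that satisfy (i) are given by~\cite{KPR93,FT03}. Splitting parts into their connected components preserves (i). The quotient graph is then $K_h$-minor-free.

A walk of length $\lambda$ visits at most $1+\beta\lambda/R$ parts in expectation. It therefore suffices to delete each vertex of the quotient with probability at most $\gamma$ so that the rest has a forest of bounded depth satisfying (iii). This is fractional treedepth-fragility, due to Dvo\v r\'ak and Sereni~\cite{DS20}. We recall why it is algorithmic.

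By~\cite{DHK05}, one can partition the vertices into $\lceil2/\gamma\rceil$ classes so that deleting any one class leaves treewidth $O_h(1/\gamma)$. Delete a random class, and complete the rest to a chordal graph of bounded clique number $\omega$~\cite{Bod96}.

Consider a breadth-first layering of a connected chordal graph with $\omega\ge2$. Each layer has clique number below $\omega$, and the neighbors of a component of a layer in the previous layer form a clique~\cite{KP08}. Delete every $j$th layer, with a random offset, and recurse on the components of the other layers. The surviving vertices of a clique lie on one root-to-leaf path. Hang each tree below the deepest surviving vertex, if any, of its clique in the previous layer. The depth is at most $j^\omega$, and a vertex is deleted with probability at most $\omega/j$. Take $j=\lceil2\omega/\gamma\rceil$.
\end{proof}

\section{Reduction to unit weights}\label{app:unit}

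Let $\Delta\le\opt$ be the largest distance between terminals. Since $\opt\le n^2\Delta$, we may delete all heavier edges and keep the component of $T$. Round each weight up to a multiple of $\eps^2\Delta/n^3$. This adds at most $\eps\Delta$ to any subgraph and at most $\eps^2\Delta/n^2$ to any path.

Call a pair of terminals \emph{tiny} if its original distance is at most $\eps\Delta/n^2$. For any other pair, path lengths change by a factor of at most $1+\eps$. Shortest paths for all tiny pairs weigh at most $\eps\Delta$ in total, before or after rounding. Adding these paths converts a spanner for either weighting into one for the other, with a loss of $1+O(\eps)$ in stretch and $O(\eps\Delta)$ in weight.

Finally, subdivide into edges of weight $\eps^3\Delta/(3n^3)$ and rescale. The resulting graph is unweighted, has $\mathrm{poly}(n/\eps)$ vertices, and its terminals are at least $3/\eps$ apart. Original edges that are only partly chosen can be dropped from any spanner.

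\section{Reduction to a light graph}\label{app:light}

We first treat walks of a single scale.

\begin{lemma}\label{lem:one}
Given $M\ge1$, $\theta>0$ and a nonempty set $U\subseteq V$, one can sample in time $f(h,M)n^{O_h(1)}$ a subgraph $G_U$ of weight at most $f(h,M)\,\theta|U|$ with the following property. From any fixed family of $p$ walks of length at most $M\theta$ with ends in $U$, one can discard at most $p/M$ walks in expectation and reroute the others in $G_U$, keeping their ends. Each walk grows by $O(\theta)$ and the weight of their union grows by $O(p\theta)$.
\end{lemma}
\begin{proof}
\emph{Step 1: few links per walk.} This step is only part of the analysis. By Lemma~\ref{lem:decomp}, there is a decomposition at scale $\theta$, of depth $\tau'$ bounded in terms of $h$ and $M$, in which at most $p/(2M)$ walks meet $Z$. Discard these walks. Call a part heavy if its subtree contains more than $b'=2\tau'^2(M+2)$ ends of walks. There are at most $2p\tau'/b'$ heavy parts.

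If a walk meets a heavy part, then its top part is heavy. Replace its portion between its first and last vertices in heavy parts by four links, through the centers of the first, top and last heavy parts. This adds at most $6\theta$ to the walk. The two outer links cost at most $\theta$ each. The inner links join a heavy center to the center of an ancestor and have length at most $(M+2)\theta$. All distinct inner links thus cost at most $p\theta$.

Each remaining subwalk lies, except possibly for one end, in a maximal subtree with no heavy part. Such a subtree has at most $b'$ subwalks, and different subtrees use disjoint sets of edges. Within each subtree, replace the subwalks by shortest paths in their union, breaking ties by a generic perturbation. Any two of these paths are disjoint or meet in a subpath. Cut them at all ends and branch vertices, of which there are $O(b'^2)$, and replace each segment by a link. Now each walk has at most $k'=O(b'^2)$ links and length at most $(M+6)\theta$.

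\emph{Step 2: the subgraph.} Independently of the walks, sample a decomposition at scale $\theta'=\theta/k'$ in which a walk of length $(M+6)\theta$ meets $Z$ with probability at most $1/(2M)$. Label each part by the distances from its center to the centers of its ancestors, rounded up to multiples of $\theta'$. Values above $(M+9)\theta$ become $\infty$. Parts that meet $U$ also get unique labels.

From the bottom up, keep only one of any set of siblings, or of roots, whose pruned labelled subtrees are isomorphic. This is the usual pruning for graphs of bounded treedepth. Since the depth and the number of other labels are bounded, at most $f(h,M)|U|$ parts remain. The isomorphisms give a map $\varphi$ to the remaining parts that preserves depth, ancestry and labels, and fixes the parts that meet $U$.

Let $G_U$ contain a shortest path from each remaining center to each ancestor's center with a finite label. Add a shortest path from each point of $U$ to the center of its part.

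\emph{Step 3: rerouting.} Expand each link into a fixed shortest path, and discard the walks that meet $Z$. For a link whose ends lie in parts $X,Y$ and whose top part is $Q$, use the paths of $G_U$ through the centers of $\varphi(X)$, $\varphi(Q)$ and $\varphi(Y)$. Their total length exceeds that of the link by at most $6\theta'$. Together with the connections at its two ends, each walk grows by at most $8\theta$. The union grows by at most $8p\theta$.
\end{proof}

\begin{lemma}\label{lem:light}
In time $f\cdot n^{O_h(1)}$ one can sample a $(1+\eps)$-spanner $G'$ for $T$ of weight at most $f\log n\cdot\st$. With probability at least $9/10$, it contains a $(1+O(\eps))t$-spanner of $G$ for $T$ of weight $(1+O(\eps))\opt$.
\end{lemma}
\begin{proof}
Use the items and strands of Section~\ref{sec:reduce}, now subdividing so that all scales are at least $\kappa$. The strands have total length $\hO(\st)$, and there are $\hO(\eta)\st$ of them.

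Let $U_0$ consist of the terminals and the popular hubs; it is spanned by a tree of weight at most $2\st$. Put $\theta_i=\Lambda^{i-x}$ with $x$ uniform in $[0,1)$, and let $U_{i+1}$ be a $\theta_{i+1}$-net of $U_i$. Every point of $U_0$ is within $2\theta_i$ of $U_i$. If $|U_i|\ge2$, then $\theta_i|U_i|=O(\st)$.

Let $G'$ be the union of
\begin{itemize}
\item a $(1+\eta)$-spanner $S'$ for $U_0$ from Theorem~\ref{thm:subset};
\item shortest paths from all items to their targets;
\item the graphs $G_{U_i}$ of Lemma~\ref{lem:one} for all $i$ with $|U_i|\ge2$, where $\theta=\theta_i$ and $M$ is a large constant multiple of $\kappa\Lambda$.
\end{itemize}
Its weight is at most $f\log n\cdot\st$.

The \emph{altitude} of an edge is the largest of $1$ and the distances from its ends to $U_0$. The edge is in \emph{band} $i$ if its altitude lies in $[\theta_i,\theta_{i+1})$. Wherever a strand passes between bands $i$ and $i+1$, insert a detour to $U_{i+1}$ and back. After every $\lceil\kappa\theta_{i+1}\rceil$ consecutive edges in band $i$, insert a detour to $U_i$ and back. Either detour has length $O(\theta_{i+1})$, and we give it \emph{charge} $\theta_{i+1}$.

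Consecutive edges of altitudes $j$ and $j+1$ lie in different bands with probability at most $1/(j\ln\Lambda)\le\eta/j$, and the charge is then at most $2j$. The expected total charge of both kinds of detours is therefore $\hO(\eta)\st$.

The turning points of the detours cut the strands into walks. A walk of band $i$ has ends in $U_i$ and length at most $M\theta_i$. If there are $p_i$ of them, then $\sum_ip_i\theta_i$ is at most the total charge plus the number of strands. Apart from detours, different bands use disjoint sets of edges of $H$.

If $|U_i|=1$, the walks of band $i$ are closed and we delete them. Otherwise we reroute them by Lemma~\ref{lem:one}, and route the discarded ones in $S'$. A discarded walk grows by a factor of at most $1+\eta$, and the discarded walks of band $i$ cost $O(p_i\theta_i)$ in expectation. So the strands now lie in $G'$. The sum of their increases in length and the increase in the weight of their union both have expectation $\hO(\eta)\st$.

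Buy each item of scale $s$ that has a strand that grew by more than $s$. This costs $\hO(1)$ times the total growth. By Lemma~\ref{lem:strands}(iii), every required pair is now joined in $G'$ by a walk of length at most $t\,d(u,v)+4s$. Lemma~\ref{lem:items} and Markov's inequality complete the proof.
\end{proof}

Applying Lemma~\ref{lem:main} to the component of $G'$ that contains $T$, with stretch parameter $(1+O(\eps))t$, proves Theorem~\ref{thm:main}.

\section{Hardness without a loss in stretch}\label{app:hard}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We reduce from vertex cover in a cubic graph $F$ on $\{1,\dots,q\}$, which is APX-hard~\cite{AK00}. The optimum $\mathrm{vc}(F)$ is at least $q/2$.

Let $P$ be the half-grid with vertices $(i,j)$ for $1\le i\le j\le q$. An edge from $(i,j)$ to $(i,j+1)$ has weight $q^2+i$, and an edge from $(i,j)$ to $(i+1,j)$ has weight $q^2$. The \emph{gates} $(i,i)$ lie in order on the outer face. For $i<j$, the unique shortest path between gates $i$ and $j$ turns once, at $(i,j)$. Its length is $g_{ij}=(j-i)(2q^2+i)$, and every other walk between these gates is longer by at least $1$.

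Let $\mu=1/(2q)$. Obtain $P'$ from $P$ as follows: for each edge $ij$ of $F$ with $i<j$, add an edge alongside the path $(i,j-1),(i,j),(i+1,j)$ that is shorter than this path by $\mu$. All these edges together save less than $1$. So the distance between gates $i$ and $j$ in $P'$ is $g_{ij}-\mu$ if $ij\in E(F)$, and $g_{ij}$ otherwise.

Let $M=\Theta_t(q^4)$ be a sufficiently large even integer such that $tM$ is an integer. Take $P'$ and a copy $tP$ of $P$ with all weights multiplied by $t$. For each $i$, add a vertex $u_i$ and
\begin{itemize}
\item an \emph{access edge} of weight $M$ from $u_i$ to gate $i$ of $P'$;
\item a \emph{spoke} of $tM$ unit edges from $u_i$ to gate $i$ of $tP$;
\item a \emph{bypass} of weight $M/2-t$ alongside the first $M/2$ edges of the spoke.
\end{itemize}
This graph is planar. The terminals are the vertices of the spokes.

Every $t$-spanner contains all spoke edges, since any other path between the ends of such an edge is longer than $t$. Suppose that $ij\in E(F)$ and that a subgraph has no access edge or bypass at either $i$ or $j$. Its $u_i$-to-$u_j$ distance is then at least $t(2M+g_{ij})$, whereas $d(u_i,u_j)\le2M+g_{ij}-\mu$. Hence a $t$-spanner of weight $qtM+x$ yields a vertex cover of size at most $x/(M/2-t)$.

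Conversely, take the spokes, all of $tP$, and the bypasses of a vertex cover. Consider a shortest path between two terminals. If it has no access edge, then avoiding bypasses stretches it by at most $(M/2)/(M/2-t)\le t$.

Otherwise it has two access edges. Terminals on one spoke are within $tM$ in our subgraph, and terminals on spokes $i\ne j$ are within $t(2M+g_{ij})$. So the only remaining case is a path between spokes $i\ne j$ that is shorter than $2M+g_{ij}$. Such a path cannot traverse a whole spoke, so it passes through $u_i$, $P'$ and $u_j$. Since $\mu<1$, its ends are exactly $u_i$ and $u_j$, and $ij\in E(F)$. A chosen bypass then saves $t\ge t\mu$, as needed.

Thus $\opt_t\le qtM+(M/2-t)\,\mathrm{vc}(F)+w(tP)$, where $w(tP)=O(M)$. Since $\mathrm{vc}(F)\ge q/2$, a $(1+\alpha)$-approximate spanner gives a vertex cover of size $(1+O(t\alpha))\,\mathrm{vc}(F)+O(1)$.
\end{proof}

\end{document}
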